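\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{remark}
\newtheorem{num}[equation]{}
\newcommand{\C}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Gc}{\check{G}}
\newcommand{\Gh}{\widehat{G}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\RGC}{\mathrm{R}\Gamma_{\mathrm{c}}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\LS}{\mathrm{LS}}
\newcommand{\Nilp}{\mathrm{Nilp}}
\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\QCoh}{\mathrm{QCoh}}
\newcommand{\IndCoh}{\mathrm{IndCoh}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Inv}{\mathrm{Inv}}
\newcommand{\Wh}{\mathrm{Wh}}
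\newcommand{\Per}{\mathsf{P}}
\newcommand{\pD}{{}^{p}D}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}

\begin{document}

\title{On Galois periods of automorphic sheaves and Langlands duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X'\to X$ be a double cover of complex projective curves, ramified or not, with $X'$ of genus at least $3$, and let $G$ be a semisimple group of adjoint type. We compute the Galois period $\RGC(\Bun_G(X),F)$ of every sheaf $F$ on $\Bun_G(X')$ with nilpotent singular support. Under the Betti geometric Langlands equivalence, the period becomes the functor of sections over the derived stack of conjugate self-dual parameters. For Galois periods, this establishes the duality between period sheaves and $L$-sheaves proposed by Ben-Zvi, Sakellaridis and Venkatesh, with no cuspidality or temperedness hypothesis. The main step unfolds the period into Whittaker coefficients on a nilpotent cone, and needs no mirabolic subgroup.
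\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\begin{num}
{\em Galois periods of automorphic forms.} Fix a quadratic extension of global fields. A cuspidal representation of $\mathrm{GL}_n$ over the larger field has a nonzero period over the smaller one exactly when its Asai $L$-function has a pole \cite{Fl}. In terms of parameters, this says that the parameter is conjugate orthogonal. For a general group, Prasad \cite{Pr} conjectures in the local setting that Galois distinction is governed by the fibres of a base change map, whose source consists of parameters twisted by the Chevalley involution.

Liu \cite{Liu} proved a geometric form of the criterion for $\mathrm{GL}_n$. For an \'etale double cover and an irreducible local system, he determined when the period of the automorphic sheaf vanishes. The relative Langlands duality of Ben-Zvi, Sakellaridis and Venkatesh \cite{BZSV} asks for much more. The period is a functor on the whole automorphic category, and the Langlands equivalence should carry it to the base change map itself. We prove this for all adjoint groups.
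\end{num}

\begin{num}
{\em The Main Theorem.} Let $\pi:X'\to X$ be a morphism of degree $2$ between connected smooth projective complex curves, with involution $\sigma$ and with $2r\geq0$ branch points. Assume that $X'$ has genus $g'\geq3$. The genus $g$ of $X$ is arbitrary. Let $G$ be a nontrivial semisimple adjoint group, with Borel subgroup $B=TN$ and dual group $\Gc$. Pullback of bundles gives
\[
f:Y=\Bun_G(X)\longrightarrow Y'=\Bun_G(X').
\]
Let $\LS$ be the stack of $\Gc$-local systems on the surface $X'$. The Betti geometric Langlands equivalence, conjectured in \cite{BZN} and proved in \cite{GLC}, reads
\[
\LL:\mathrm{Shv}_{\Nilp}(Y')\overset{\sim}{\longrightarrow}\IndCoh_{\Nilp}(\LS).
\]
We fix its cohomological shift in \ref{num:inputs}.

Let $\theta$ be an involution of $\Gc$ that inverts a maximal torus. Consider $\Gc\rtimes\langle\theta\rangle$-local systems on the orbifold $[X'/\sigma]$, with an identification of the associated double cover with $X'$, whose monodromy at every orbifold point is $\Gc$-conjugate to $\theta$. They form a derived stack $Z$. Restriction to $X'$ is the base change map
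\[
\zeta:Z\longrightarrow\LS .
\]

\begin{maintheorem}
There is an isomorphism
\[
\RGC(Y,f^*F)\;\simeq\;\RG(Z,\zeta^!\,\LL F)\,[\dim Y'+r\dim N],
\]
functorial in $F\in\mathrm{Shv}_{\Nilp}(Y')$.
\end{maintheorem}

The left side pairs $F$ with the period sheaf $f_!\C$. The right side pairs $\LL F$ with the $L$-sheaf $\zeta_*\omega_Z$. The theorem is thus the Betti duality of \cite{BZSV} for the Galois symmetric space, with the dual side predicted by \cite{Pr}.

Let $E$ be any $\Gc$-local system on $X'$. The direct image of $\C$ under $E:\mathrm{pt}\to\LS$ lies in the tempered subcategory $\QCoh(\LS)\subset\IndCoh_{\Nilp}(\LS)$. It corresponds to a Hecke eigensheaf $\mathsf{Aut}_E$, which is the usual one when $E$ is irreducible. Let $Z_E$ be the derived fibre of $\zeta$ at $E$.

\begin{corollary}\label{cor:intro}
For every $E$, irreducible or not, we have
\[
\RGC(Y,f^*\mathsf{Aut}_E)\simeq\RG(Z_E,\cO)[r\dim B].
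\]
In particular, the period is nonzero if and only if $E$ is a base change. Its cohomology in the top degree $-r\dim B$ is the ring of functions on the affine scheme of descents of $E$.
\end{corollary}

For $G=\mathrm{PGL}_n$, a descent is a conjugate-symmetric perfect pairing $E\otimes\sigma^*E\to\C$ of determinant one. The condition is then Liu's conjugate orthogonality.
\end{num}

\begin{num}
{\em Unfolding without a mirabolic subgroup.} Liu's proof, like Lysenko's geometric Rankin--Selberg method \cite{Ly}, depends on the mirabolic subgroup of $\mathrm{GL}_n$. The next theorem replaces that calculation for every $G$. For a dominant coweight $\lambda$, let $X^\lambda$ be the variety of divisors on $X$ with dominant coweights as coefficients and total degree $\lambda$.

\begin{theorem}\label{the:unfold}
If $\LL F$ is perfect, then $\RGC(Y,f^*F)[-r\dim B]$ has an exhaustive increasing filtration with associated graded
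\[
\bigoplus_\lambda\RG(X^\lambda,\cW^\lambda(F)).
\]
The costalk of $\cW^\lambda(F)$ at a divisor $D$ is the Whittaker coefficient of $F$ at $\pi^*D$.
\end{theorem}

To prove it, we microlocalize $F$ along $f$. The period becomes the cohomology of a sheaf on a stack of nilpotent Higgs fields on $X$. A generically regular field has a divisor $D$ and contributes the Whittaker coefficient at $\pi^*D$. The other fields contribute nothing. For this we apply a suitable Hecke operator at many points and use Artin vanishing, which pushes their contribution into arbitrarily negative degrees.
\end{num}

\begin{num}
{\em Relation with earlier work.} Feng and Wang \cite{FW} proved the duality for the Tate and Hecke periods. Chen and Wang \cite{CW} proved the Gross--Prasad case over the neutral component of the irreducible locus, in the de Rham setting. Our theorem concerns Betti sheaves and adjoint groups. We make no claim in positive characteristic, where \cite{Liu} and \cite{Ly} also apply.

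Several ideas are borrowed. F\ae rgeman and Raskin \cite{FR} related temperedness to generically regular Higgs fields, and Beraldo \cite{Be} related non-tempered objects to infinite connectivity. Nadler and Taylor \cite{NT} showed that the first Whittaker coefficient is a microstalk; Proposition \ref{pro:whit} is a relative analogue. The contraction of the generically regular locus onto spaces of divisors is also used by Taylor \cite{Ta}. The way level structures enter hyperbolic localization is taken from Drinfeld and Gaitsgory \cite{DG}. For microlocalization on stacks and a microlocal view of period sheaves, see \cite{HKR} and \cite{KKPS}.
\end{num}

\begin{num}
{\em Structure of the paper.} Section \ref{sec:param} treats the spectral side. Section \ref{sec:steps} lists the results we quote and reduces the Main Theorem to three propositions. These concern irregular Higgs fields, regular Higgs fields and non-tempered sheaves, and are proved in Sections \ref{sec:irr}, \ref{sec:reg} and \ref{sec:bound}.
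\end{num}

\begin{num}
{\em Notations and conventions.} Automorphic sheaves are complexes of sheaves of $\C$-vector spaces in the analytic topology. Stalks may have infinite dimension unless the sheaf is called constructible. All functors are derived, and are defined on Artin stacks by smooth descent. We write $D^{\leq a}$ for the usual t-structure and $\pD^{\leq a}$ for the perverse one.

Let $\Br\subset X$ be the branch locus. Write $\pi_*\cO_{X'}=\cO_X\oplus L^{-1}$, so that $\deg L=r$, and put $\Omega_L=\Omega_X\otimes L$, so that $\pi^*\Omega_L=\Omega_{X'}$. Set
\[
u=\dim N,\qquad c=(g-1+r)\dim G,\qquad d=(g-1)\dim G+ru.
\]
Then $c=\dim Y'-\dim Y$, $c-d=r\dim B$ and $c+d=\dim Y'+ru$.

The opposite Borel subgroup is $B^-=TN^-$, the simple roots are $\alpha_i$, and $\fg=\bigoplus\fg_j$ is the grading by $\rho^\vee$. We identify $\fg^*$ with $\fg$. For $\lambda$ in the monoid $\Lambda^+$ of dominant coweights, put $|\lambda|=\langle2\rho,\lambda\rangle$, and let $V^\lambda$ be the irreducible representation of $\Gc$. A representation $V$ and a point $y\in X'$ give a vector bundle $V_y$ on $\LS$, locally constant in $y$.
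\end{num}

\section{Conjugate self-dual parameters}\label{sec:param}

\begin{num}\label{num:inv}
{\em Local descents.} Let $\Gh$ be any extension of $\mathbb{Z}/2$ by $\Gc$. The scheme $\Inv$ of involutions in $\Gh\setminus\Gc$ is smooth, and is a finite disjoint union of $\Gc$-conjugacy classes. The trace of an involution $w$ on $\check\fg$ is at least $-\mathrm{rk}\,G$, with equality exactly when $w$ inverts a maximal torus. In that case we call $w$ {\em split}. The class of $w$ therefore has dimension at most $\dim B$, with equality exactly when $w$ is split.

The split involutions form at most one class $C$. Indeed, after conjugation two of them invert the same torus, so they are $w$ and $s^2w=sws^{-1}$ with $s$ in that torus. If $C\neq\emptyset$, then $\Gh\simeq\Gc\rtimes\langle\theta\rangle$.

A {\em multidisc} is a finite disjoint union $U\subset X$ of open discs, each meeting $\Br$ in at most one point. Suppose that $U$ has $k_0$ {\em ordinary} discs, which miss $\Br$, and $k_1$ {\em branch} discs. A descent of $E$ over $U$ is an extension of $E|_{\pi^{-1}U}$ to a $\Gh$-local system on $[\pi^{-1}U/\sigma]$, compatible with the maps to $\mathbb{Z}/2$. Descents form a bundle $Z_U^+\to\LS$ with fibre $\Gc^{k_0}\times\Inv^{k_1}$. Let $Z_U$ be the part with fibre $\Gc^{k_0}\times C^{k_1}$, and let $\cO_U\in\QCoh(\LS)$ be its algebra of functions. An inclusion $U_1\subset U_2$ gives a map $\cO_{U_1}\to\cO_{U_2}$.
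\end{num}

\begin{num}
{\em Large monodromy.} Write $\LS=\cR/\Gc$ with $\cR=\mathrm{Hom}(\pi_1(X'),\Gc)$. We say that $E$ is {\em large} if the monodromy of $(E,\sigma^*E)$ is Zariski dense in $\Gc\times\Gc$.

\begin{lem}\label{lem:large}
The scheme $\cR$ is a normal complete intersection of the expected dimension, so $\LS$ has no derived structure. The points of $\cR$ that are not large lie in a countable union of subvarieties of codimension at least $2$.
\end{lem}
\begin{proof}
Every component of $\cR$ has dimension at least $e=(2g'-1)\dim G$. For a subgroup $H\subset\Gc$, the tangent spaces of $\mathrm{Hom}(\pi_1(X'),H)$ have dimension $(2g'-1)\dim H+h^2(\mathfrak h_E)$.

Suppose that $E$ is reducible. Choose a minimal parabolic $P=MN_P$ of $\Gc$ containing its monodromy. The induced $M$-local system is irreducible, so
\[
h^2(\mathfrak p_E)\leq\dim Z(M)+\dim N_P\leq2\dim N_P.
\]
After conjugation by $\Gc$, such points fill a set of dimension at most $e-(2g'-4)\dim N_P\leq e-2$. At an irreducible point we have $H^0(\check\fg_E)=H^2(\check\fg_E)=0$, so $\cR$ is smooth of dimension $e$ there. The first assertion follows by Serre's criterion.

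An irreducible $E$ has a reductive monodromy group $H$, and $h^2(\mathfrak h_E)=0$. Up to conjugacy there are countably many such $H$. Each $H\neq\Gc$ accounts for a set of codimension at least $(2g'-2)\dim(\Gc/H)$.

Finally, suppose that $E$ has dense monodromy but is not large. By Goursat's lemma there is an isomorphism $\varphi:\sigma^*\mathfrak a_E\to\mathfrak a'_E$ of local systems of Lie algebras, for simple factors $\mathfrak a,\mathfrak a'$ of $\check\fg$. At a general point of this constructible locus, a tangent vector $v\in H^1(X',\check\fg_E)$ satisfies $\varphi\sigma^*v_{\mathfrak a}=v_{\mathfrak a'}$. If $\mathfrak a\neq\mathfrak a'$, this imposes $(2g'-2)\dim\mathfrak a'$ conditions. If $\mathfrak a=\mathfrak a'$, then $\varphi\sigma^*$ is an involution by Schur's lemma. By the Lefschetz formula, the number of conditions is
\[
(g'-1)\dim\mathfrak a+\tfrac12\sum_{\sigma y=y}\mathrm{tr}\,\varphi_y\;\geq\;(3g'-3-r)\,\mathrm{rk}\,\mathfrak a.
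\]
This is at least $2$, because $r\leq g'+1$.
\end{proof}
\end{num}

\begin{num}
{\em From local to global.} Here we take $\Gh=\Gc\rtimes\langle\theta\rangle$.

\begin{lem}\label{lem:global}
The map $\zeta$ is affine, and $\zeta_*\cO_Z\simeq\mathrm{colim}_U\,\cO_U$ in $\QCoh(\LS)$, where $U$ runs over multidiscs. For a perfect complex $\mathcal E$ on $\LS$ we have $\zeta^!\mathcal E\simeq\zeta^*\mathcal E[-2d]$.
\end{lem}
\begin{proof}
The multidiscs containing a given point form a cofiltered poset. So $X'$ is the homotopy colimit of the $\pi^{-1}U$, equivariantly for $\sigma$ \cite[A.3.1]{Lu}. Hence $Z=\lim_UZ_U$ over $\LS$, and $\zeta_*\cO_Z$ is the colimit of the $\cO_U$ in commutative algebras. The diagram inverts isotopy equivalences of marked multidiscs. After these are inverted, the index category becomes sifted \cite[\S2]{AFT}. The colimit can therefore be computed in $\QCoh(\LS)$.

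The standard presentation of the orbifold gives $Z=(M\times_{\Gc}\{1\})/\Gc$, a derived fibre product in which $M$ is a product of $2g$ components of $\Gh$ and $2r$ copies of $C$. All these factors have invariant volume forms. So $Z$ is quasi-smooth, and $\omega_Z$ is $\cO_Z$ shifted by $(2g-2)\dim G+2r\dim B$. Likewise $\omega_{\LS}$ is $\cO$ shifted by $(2g'-2)\dim G$. The two shifts differ by $2d$.
\end{proof}
\end{num}

\section{Steps for the proof}\label{sec:steps}

\begin{num}\label{num:inputs}
{\em Results quoted from the geometric Langlands program.} A $\Lambda^+$-valued divisor $D'$ on $X'$ determines a $T$-bundle whose $\alpha_i$-component is $\Omega_{X'}^{-1}(\langle\alpha_i,D'\rangle)$. Let $\Bun_{N^-}^{D'}$ classify $B^-$-bundles inducing this $T$-bundle. It has a map $p$ to $Y'$, and a function $\chi$ given by the sum of the extension classes in $H^1(X',\Omega_{X'})=\C$. The Whittaker coefficient is
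\[
\Wh_{D'}(F)=\RG_{\{\mathrm{Re}\,\chi\geq0\}}(\Bun_{N^-}^{D'},p^!F)\,[\dim Y'-\dim\Bun_{N^-}^{D'}].
\]
We use the following four facts. A choice of theta characteristic removes the half twist in \cite{GLC}, and statements about regular holonomic $D$-modules are read through the Riemann--Hilbert correspondence.

(L1) (\cite{GLC}, \cite{NY}.) The equivalence $\LL$ carries the Hecke functor $H_{V,y}$ to $V_y\otimes-$, compatibly with motion and fusion of the points. We normalize it by $\RG(\LS,\LL F)=\Wh_0(F)$. Compact objects correspond to $\Coh_{\Nilp}(\LS)$.

(L2) (The Casselman--Shalika formula \cite{FGV}; see also \cite{FR}.) If $D'=\sum\lambda_az_a$ with distinct points $z_a$, then $\Wh_{D'}\simeq\Wh_0\circ\prod_aH_{V^{\lambda_a},z_a}$. This holds in families as the $z_a$ move. Another convention replaces $\lambda_a$ by $-w_0\lambda_a$, which would change nothing below.

(L3) (\cite{FR}; for the shift see \cite{NT}.) On constructible sheaves with nilpotent singular support, every $\Wh_0\circ H_{V,y}$ is exact for the perverse t-structure. The same holds for any reductive group.

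(L4) (\cite[III]{GLC}, \cite[\S1.4]{GR}, \cite{AGKRRV}, \cite{DG}.) For a parabolic $P$ with Levi quotient $M$, consider $Y'\overset{p}{\leftarrow}\Bun_P(X')\overset{q}{\to}\Bun_M(X')$ and the adjoint functors
\[
\mathrm{Eis}_P=p_!q^*[\dim q],\qquad\mathrm{CT}_P=q_*p^![-\dim q].
\]
On constructible sheaves they preserve nilpotent singular support, and $q_!p^*$ for $P$ is isomorphic to $q_*p^!$ for the opposite parabolic $P^-$. The Langlands functors carry $\mathrm{Eis}_P$ to its spectral counterpart $p_*q^*$, up to a translation and a fixed shift.

The spectral map $p$ is proper. So (L3) for $M$ and (L4) give a constant $a_0$ such that
\begin{equation}\label{eq:eis}
\Wh_0(H_{V,y}\,\mathrm{Eis}_PF_M)\in D^{\leq a_0}
\end{equation}
for all $P$, all $V$ and all constructible $F_M\in\pD^{\leq0}$ with nilpotent singular support.

Fix $y_0\in X'$. Put $F_V=\LL^{-1}(V_{y_0})$ and $A=\cO(\cR)^{\Gc}$. Since $\cR$ is affine and $\Gc$ is reductive, there are no higher Ext groups between the $F_V$.

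\begin{lem}\label{lem:finite}
(1) If $F$ is compact, the total cohomology of each stalk of $F$ is a finitely generated $A$-module.

(2) Each $F_V$ lies in $\pD^{\leq0}$.
\end{lem}
\begin{proof}
(1) Stalk functors on $\mathrm{Shv}_{\Nilp}(Y')$ preserve limits and colimits, so they are corepresented by compact objects \cite[Appendix G]{AGKRRV}. It suffices to show that $\bigoplus_i\mathrm{Ext}^i(\mathcal F,\mathcal G)$ is finite over $A$ for $\mathcal F,\mathcal G\in\Coh_{\Nilp}(\LS)$.

This is the space of $\Gc$-invariants in the corresponding Ext module on $\cR$. By Gulliksen's theorem, that module is finite over $\cO(\cR\times\check\fg)$, where linear functions on $\check\fg$ have degree $2$. It is supported on pairs $(E,e)$ with $e$ nilpotent and fixed by the monodromy \cite{AG}. The centralizer of $e$ lies in its Jacobson--Morozov parabolic. Hence the orbit closure of $(E,e)$ contains a point $(E_0,0)$. Invariant functions of positive degree therefore vanish on the support and act nilpotently, which proves the claim.

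(2) Suppose that the support condition for $\pD^{\leq0}$ fails at some stalk. Choose a maximal ideal of $A$ in the support of the top cohomology of that stalk. Let $F'$ be the tensor product of $F_V$ with the Koszul complex on generators of this ideal. By (1) and Nakayama's lemma, $F'$ is constructible and ${}^p\tau^{>0}F'\neq0$. But $F'$ is an iterated extension of objects $F_V[i]$ with $i\geq0$, and $\mathrm{RHom}(F_V,-)=\Wh_0\circ H_{V^*,y_0}$. By (L3), the map $F'\to{}^p\tau^{>0}F'$ is zero, a contradiction.
\end{proof}

In particular, compact objects are bounded on every chart of finite type. We will microlocalize only locally bounded complexes.
\end{num}

\begin{num}
{\em Microlocalization.} Let $\phi:S\to S'$ be a representable local complete intersection morphism of stacks, of virtual codimension $c_\phi$. Let $N_\phi$ be its normal bundle stack and $N^*_\phi$ its classical conormal cone. The normal deformation $\mathcal D_\phi\to\mathbb A^1$ has special fibre $N_\phi$ and equals $S'\times\mathbb G_m$ elsewhere \cite{HKR}. With $j:S'\times\mathbb R_{>0}\to\mathcal D_\phi$, put
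\[
\nu_\phi F=j_*(F\boxtimes\C)|_{N_\phi},\qquad
\mu_\phi F=\mathrm{pr}_{2!}\big(\mathrm{pr}_1^*\nu_\phi F\otimes\C_{\{\mathrm{Re}\langle v,\xi\rangle\leq0\}}\big)[c_\phi],
\]
using the two projections of $N_\phi\times_SN^*_\phi$. For a closed embedding of manifolds, $\mu_\phi$ is Sato's microlocalization shifted by $c_\phi$. It has the following properties.

(M1) $\RGC(N^*_\phi,\mu_\phi F)=\RGC(S,\phi^*F)[-c_\phi]$.

(M2) If $\phi=v\circ\phi_1$ with $v$ smooth, then $\mu_{\phi_1}(v^*F[\dim v])$ is the extension by zero of $\mu_\phi F$ along $N^*_\phi\subset N^*_{\phi_1}$.

(M3) Under a Tor-independent base change $h:S'_1\to S'$, microlocalization commutes with $h_*$ if $h$ is proper, and with $h^*$ if $h$ is smooth.

(M4) Let $S$ and $S'$ be smooth and $F$ weakly constructible. Then $\mu_\phi F$ is supported on the preimage of the singular support of $F$. If $F\in\pD^{\leq0}$, then $\mu_\phi F\in\pD^{\leq0}$.

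The first three follow from smooth and proper base change and from the functoriality of the Fourier--Sato transform, as in \cite[\S\S3.7, 4.2, 4.3]{KS}. They reduce (M4) to the case of a closed embedding, which is \cite[\S\S5.4, 10.3]{KS}.
\end{num}

\begin{num}
{\em Three propositions.} The relative tangent complex of $f$ at a bundle $\mathcal P$ is $\RG(X,\fg_{\mathcal P}\otimes L^{-1})$. So $N_f^*$ is the stack $\cH$ of pairs $(\mathcal P,\xi)$ with $\xi\in H^0(X,\fg_{\mathcal P}\otimes\Omega_L)$. It maps to $T^*Y'$ by $\xi\mapsto\pi^*\xi$. For $W\subset\cH$ open or closed in the analytic topology, put
\[
\Per_W(F)=\RGC(W,\mu_fF)[d].
\]
By (M1), $\Per_\cH$ is the normalized period $\Per(F):=\RGC(Y,f^*F)[-r\dim B]$.

Write $\Per_{\mathrm{irr}}$ for the closed set where $\xi$ is nowhere regular. For a multidisc $U$, write $\Per_U$ for the open set $\cH_U$ where $\xi$ is regular at every point outside $U$. Perfect complexes generate $\QCoh(\LS)$, so there is a unique $K_U\in\QCoh(\LS)$ such that
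\[
\Per_U(\LL^{-1}\mathcal E)=\RG(\LS,\mathcal E\otimes K_U)
\]
functorially in the perfect complex $\mathcal E$.

\begin{proposition}\label{pro:irr}
If $\LL F$ is perfect, then $\Per_{\mathrm{irr}}(F)=0$.
\end{proposition}

\begin{proposition}\label{pro:reg}
With $\Gh=\Gc\rtimes\langle\theta\rangle$, the diagrams $U\mapsto K_U$ and $U\mapsto\cO_U$ are isomorphic.
\end{proposition}

\begin{proposition}\label{pro:bound}
There is a constant $a$ such that $\Per(F)\in D^{\geq-a}$ whenever $\LL F$ lies in $\Coh_{\Nilp}(\LS)$ and in degrees $\geq0$.
\end{proposition}
\end{num}

\begin{num}
{\em Proof of the Main Theorem and Corollary \ref{cor:intro}.} A generically regular $\xi$ is irregular on a finite set, and the multidiscs containing that set form a cofiltered poset. Checking on stalks, we see that $\mathrm{colim}_U\,\C_{\cH_U}$ is the constant sheaf on the generically regular locus, extended by zero. So for perfect $\mathcal E$, Propositions \ref{pro:irr} and \ref{pro:reg} and Lemma \ref{lem:global} give
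\begin{equation}\label{eq:perf}
\Per(\LL^{-1}\mathcal E)\simeq\mathrm{colim}_U\,\RG(\LS,\mathcal E\otimes K_U)\simeq\RG(Z,\zeta^*\mathcal E).
\end{equation}
Both ends commute with colimits, so they agree on all of $\QCoh(\LS)$. This proves Corollary \ref{cor:intro}, because $Z_E$ is affine.

Put $\Phi_1=\Per\circ\LL^{-1}$ and $\Phi_2=\RG(Z,\zeta^!-)[2d]$. They agree on perfect complexes by \eqref{eq:perf}. On $\Coh_{\Nilp}(\LS)$, both are left t-exact up to a shift. For $\Phi_1$ this is Proposition \ref{pro:bound}. For $\Phi_2$ it follows from $\RG(Z,\zeta^!\mathcal F)=\mathrm{RHom}(\mathbb D\mathcal F,\zeta_*\omega_Z)$, where $\mathbb D$ is Serre duality.

Let $\mathcal F\in\Coh_{\Nilp}(\LS)$. Resolve $\mathbb D\mathcal F$ by vector bundles, take naive truncations, and dualize. Since $\LS$ is Gorenstein, we get a tower of maps $\mathcal F\to\mathcal E_m$ with $\mathcal E_m$ perfect. This tower is cofinal among maps from $\mathcal F$ to perfect complexes. The fibres of these maps lie in $\Coh_{\Nilp}(\LS)$, in degrees tending to $+\infty$. Therefore $\Phi_i(\mathcal F)=\lim_m\Phi_i(\mathcal E_m)$.

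Thus on $\Coh_{\Nilp}(\LS)$ each $\Phi_i$ is the right Kan extension of its restriction to perfect complexes. So $\Phi_1\simeq\Phi_2$ on compact objects, and hence on all objects. The shift in the theorem is $2d+r\dim B=\dim Y'+ru$. \qed
\end{num}

\section{Hecke operators and irregular Higgs fields}\label{sec:irr}

\begin{num}
{\em Moving a modification across the cover.} Let $\Sigma\subset X\setminus\Br$ be finite, and choose a point $y$ over each $x\in\Sigma$. Then $\pi$ identifies the formal discs at $y$, $\sigma y$ and $x$. We describe the constructions at one point; they are performed at every point of $\Sigma$.

Let $Y'_m$ classify bundles on $X'$ together with an identification of their restrictions to $my$ and $m\sigma y$. It is smooth over $Y'$, of relative dimension $m|\Sigma|\dim G$. The map $f$ lifts to $f_m:Y\to Y'_m$. The conormal cone $\cH_m$ of $f_m$ consists of Higgs fields with values in $\Omega_L(m\Sigma)$.

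A {\em chain} is a sequence $\mathcal L_0,\dots,\mathcal L_k$ of $G$-bundles on the formal disc that are identified on the punctured disc. A {\em kernel} is a constructible complex $\cK$ with bounded support on the stack of chains. We always restrict to a bounded closed set of chains containing that support. Forgetting the inner terms of a chain gives a direct image $\overline\cK$ on the local Hecke stack. Let $\iota$ be the involution of the local Hecke stack that exchanges its two bundles.

For $0\leq i\leq k$, let $\cT_{i,m}$ classify the following data:
\begin{itemize}
\item a point of $Y'_m$, whose restrictions to the discs at $y$ and $\sigma y$ are both called $\mathcal L_i$;
\item successive modifications $\mathcal L_{i-1},\dots,\mathcal L_0$ at $y$;
\item successive modifications $\mathcal L_{i+1},\dots,\mathcal L_k$ at $\sigma y$.
\end{itemize}
There is a proper map $h:\cT_{i,m}\to Y'_m$, and a map $h':\cT_{i,m}\to Y'$ that records the fully modified bundle. For large $m$, the $m$-th congruence subgroup of $\mathrm{Aut}(\mathcal L_i)$ fixes the whole chain. Then $\cK$ defines a complex on $\cT_{i,m}$, and we put
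\[
H^i_\cK F=h_*(h'^*F\otimes\cK)[m|\Sigma|\dim G].
\]

\begin{lem}\label{lem:move}
Let $W$ be an open or closed condition that depends only on the restriction of a Higgs bundle to $X\setminus\Sigma$, and let $W_m\subset\cH_m$ be the locus it defines. Then
\[
\RGC(W_m,\mu_{f_m}H^i_\cK F)[d]
\]
is canonically independent of $i$ and $m$. It equals both $\Per_W(H_{\overline\cK,\sigma y}F)$ and $\Per_W(H_{\iota\overline\cK,y}F)$.
\end{lem}
\begin{proof}
Let $\cT$ classify a bundle on $X\setminus\Sigma$ together with a chain of extensions to $X$. For all $i$ and $m$ we have $\cT=Y\times_{Y'_m}\cT_{i,m}$. The conormal cone of $\cT\to\cT_{i,m}$ consists of Higgs fields with a pole of order at most $m$ relative to $\mathcal L_i$. By (M3), our complex is obtained by microlocalizing $h'^*F\otimes\cK[m|\Sigma|\dim G]$ along $\cT\to\cT_{i,m}$ and integrating over the locus defined by $W$.

Now consider triples consisting of a point of $Y'$, an isomorphism $\gamma$ between its restrictions to the two punctured discs, and a chain joining its two lattices. The stack $\cT_{i,m}$ is obtained by remembering $\gamma$ only modulo the $m$-th congruence subgroup of $\mathcal L_i$. For $m'\gg m$, this subgroup contains the $m'$-th congruence subgroup of any $\mathcal L_{i'}$. We get smooth maps $\cT_{i',m'}\to\cT_{i,m}$. Their relative dimension is $(m'-m)|\Sigma|\dim G$, because the loop group is unimodular.

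These maps are transitive, and are compatible with $h'$, with $\cK$ and with the maps from $\cT$. On conormal cones they induce the inclusion of Higgs fields. So (M2) gives the independence.

For $i=0$, the complex $H^i_\cK F$ is the shifted pullback of $H_{\overline\cK,\sigma y}F$ from $Y'$. For $i=k$, it is the shifted pullback of $H_{\iota\overline\cK,y}F$. Another application of (M2) finishes the proof.
\end{proof}

Pullback by $\iota$ commutes with fusion and preserves parity. It therefore defines an action of $\mathbb Z/2$ on the symmetric monoidal category $\mathrm{Rep}(\Gc)$, with $\iota V^\lambda\simeq(V^\lambda)^*$.

\begin{corollary}\label{cor:beta}
For $y\in\pi^{-1}(U\setminus\Br)$ there are isomorphisms
\[
\beta_{V,y}:V_y\otimes K_U\overset{\sim}{\longrightarrow}(\iota V)_{\sigma y}\otimes K_U,
\]
natural in $V$ and $U$ and locally constant in $y$. They satisfy $\beta_{\iota V,\sigma y}\,\beta_{V,y}=1$. If $y_1\neq\sigma y_2$, then $\beta_{V_1,y_1}$ and $\beta_{V_2,y_2}$ commute. If $y_1=y_2=y$, their composite is $\beta_{V_1\otimes V_2,y}$.
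\end{corollary}
\begin{proof}
Apply the lemma with $k=1$ and $W=\cH_U$. Reversing the chain gives $\beta_{\iota V,\sigma y}\beta_{V,y}=1$.

The same construction works over the space of tuples $(y_a)$ with $y_a\neq\sigma y_b$ for all $a,b$, using the Beilinson--Drinfeld Hecke stack. Indeed, $\pi$ is still an isomorphism on the formal neighbourhood of $\bigcup y_a$. By (L1), Hecke transforms of $F$ are locally constant in the tuple, so their microlocalization commutes with restriction in the parameter. We obtain isomorphisms of local systems, compatible with restriction to diagonals.

Where $y_1\neq y_2$, the index $i$ may be changed at the two points separately and in either order. So the two-point isomorphism is the composite of the one-point isomorphisms, in either order. (The parity sign in the commutativity constraint occurs twice and cancels.) By local constancy, this identity extends across $y_1=y_2$, where the kernel is the fusion product.
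\end{proof}
\end{num}

\begin{num}
{\em A costandard kernel.} Let $\nabla$ be the $*$-extension to the affine Grassmannian of the constant perverse sheaf on the orbit $\Gr^{2\rho^\vee}$.

\begin{lem}\label{lem:nabla}
We have ${}^pH^j(\nabla)\neq0$ for some $j\geq u$.
\end{lem}
\begin{proof}
Let $S^0$ be the $N((t))$-orbit of the base point. Put $I=S^0\cap\Gr^{2\rho^\vee}$ and $l=\dim I$, so that $\dim\Gr^{2\rho^\vee}=2l$. The functor $\RGC(S^0,-)$ is t-exact on spherical complexes \cite{MV}. Suppose that the lemma fails, and apply this functor to the Verdier dual of $\nabla$. We find that $H^i_c(I)=0$ for $i\leq2l-u$. The Hodge types $(p,p')$ of $H_c^i(I)$ satisfy $p,p'\geq i-l$. So only types with $p,p'>l-u$ occur.

On the other hand, by Macdonald's formula \cite{Ma}, the number $q^{-l}|I(\mathbb F_q)|$ is the multiplicity of the weight $0$ in
\[
\sum_{J}(-q^{-1})^{|J|}\,\mathrm{ch}\Big(2\rho^\vee-\sum_{\alpha^\vee\in J}\alpha^\vee\Big).
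\]
Here $J$ runs over sets of positive coroots, and $\mathrm{ch}$ is given by Weyl's character formula. The unique $J$ with $|J|=u$ contributes the trivial character. So $|I(\mathbb F_q)|$ is a polynomial in $q$ containing the term $(-1)^uq^{l-u}$. By \cite{Ka}, the type $(l-u,l-u)$ occurs, a contradiction.
\end{proof}
\end{num}

\begin{num}
{\em Proof of Proposition \ref{pro:irr}.} The bundles $V_{y_0}$ generate the perfect complexes under shifts, cones and retracts. So we may take $F=F_V$.

Fix a reduced divisor $\Sigma_0$ with an embedding $L\subset\cO(\Sigma_0)$. Let $\Sigma$ consist of $s$ points outside $\Sigma_0\cup\Br$. Below, $O(1)$ is bounded independently of $s$ and $V$.

The orbit $\Gr^{\rho^\vee}$ is an affine bundle over $G/B$. Let $\mathbb O\subset\Gr^{\rho^\vee}\times\Gr^{\rho^\vee}$ be the open set where the two flags are opposite. It is affine, because $G/T$ is. It is stable under $G[[t]]\times_GG[[t]]$. Let $\cK$ be the $*$-extension of $\C_{\mathbb O}[\dim\mathbb O]$, viewed as a kernel on chains $\mathcal L_0,\mathcal L_1,\mathcal L_2$ with $\mathcal L_1$ as base point. The convolution map is an isomorphism over $\Gr^{2\rho^\vee}$, and the preimage of this orbit is given by $\mathbb O$. Hence $\overline\cK=\nabla$.

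Use $\cK$ at each point of $\Sigma$. By its equivariance, $F^\sharp=H^1_\cK F_V$ is already defined on $Y'_1$. Lemma \ref{lem:move} and (M2) give
\begin{equation}\label{eq:sharp}
\Per_{\mathrm{irr}}(H_{\nabla,\Sigma}F_V)=\RGC(W_1,\mu_{f_1}F^\sharp)[d].
\end{equation}
Here $W_1\subset\cH_1$ is the nowhere regular locus, and $H_{\nabla,\Sigma}$ applies $\nabla$ at one point above each point of $\Sigma$. We bound the right side in three steps.

{\em First, $F^\sharp\in\pD^{\leq0}$.} On the open part of $\cT_{1,1}$ defined by $\mathbb O^s$, the map $h$ is affine, the map $h'$ is smooth, and $F^\sharp=h_*h'^*F_V[\dim h']$. Apply Lemma \ref{lem:finite}(2) and Artin vanishing, which holds for weakly constructible sheaves \cite[\S10.3]{KS}.

{\em Second, $F^\sharp$ has nilpotent singular support.} Choose an equivariant normal crossings compactification of $\mathbb O^s$ that maps to $(\Gr\times\Gr)^s$. Using the closures of its strata, we write $F^\sharp$ as a finite extension of shifts of complexes $h_*h'^*F_V$, in which $h$ is smooth and proper and $h'$ is smooth. A covector $\xi$ in the singular support of such a complex satisfies $h^*\xi=h'^*\xi'$ for some nilpotent $\xi'$ \cite[\S5.4]{KS}. Pair this identity with infinitesimal modifications at a point away from $\pi^{-1}\Sigma$. It follows that the Higgs fields $\xi$ and $\xi'$ agree generically.

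{\em Third, the nilpotent part of $W_1$ has dimension at most $s(u-1)+O(1)$.} Consider the stack of bundles on $X$ with a flag at each point of $\Sigma\cup\Sigma_0$. The nilpotent cone in its cotangent stack is isotropic, by Ginzburg's argument \cite{Gi}. Indeed, a nilpotent field lies in the nilradical of some $B$-reduction, so it pulls back to zero on the stack of $B$-reductions in fixed relative position to the flags. This cone therefore has dimension at most $su+O(1)$. Every nilpotent point of $W_1$ lifts to it. The fibre is a product of Springer fibres of irregular elements, so it has dimension at least $s$. This gives the bound.

By (M4), the complex \eqref{eq:sharp} lies in degrees at most $s(u-1)+O(1)$.

By Lemma \ref{lem:nabla}, choose $j\geq u$ and a summand $\mathrm{IC}_\eta$ of ${}^pH^j(\nabla)$. The perverse filtration of $\nabla^{\boxtimes s}$ gives a filtration of $H_{\nabla,\Sigma}F_V$ by shifts of objects $F_{V'}$. It splits, since there are no higher Ext groups between these objects. So $F_{V\otimes(V^\eta)^{\otimes s}}[-js]$ is a direct summand of $H_{\nabla,\Sigma}F_V$, and
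\[
\Per_{\mathrm{irr}}(F_{V\otimes(V^\eta)^{\otimes s}})\in D^{\leq-s+O(1)}.
\]
The bound is uniform in $V$. Replace $V$ by $V\otimes(V^{\eta*})^{\otimes s}$ and pass to the direct summand $F_V$. We get $\Per_{\mathrm{irr}}(F_V)\in D^{\leq-s+O(1)}$ for every $s$, so $\Per_{\mathrm{irr}}(F_V)=0$. \qed
\end{num}

\section{Regular Higgs fields and Whittaker coefficients}\label{sec:reg}

\begin{num}\label{num:strata}
{\em Stratification.} Let $F$ be compact. By (M4), $\mu_fF$ is supported on nilpotent fields. Let $\cN\subset\cH$ be the locus of nilpotent, generically regular fields. A point $\xi$ of $\cN$ lies in $\fn\otimes\Omega_L$ for a unique $B$-reduction. The zeros of its simple root components form a $\Lambda^+$-valued divisor $D(\xi)$, and $\xi$ is regular exactly away from $D(\xi)$. Since $G$ is adjoint, the divisor determines the $T$-bundle together with the image $\xi_D$ of $\xi$ in $\fg_1\otimes\Omega_L$.

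Let $\cN^\lambda$ be the locus where $D(\xi)$ has degree $\lambda$, and let $\kappa:\cN^\lambda\to X^\lambda$ be the resulting map. In a specialization of $B$-reductions, saturation raises $\deg\fn$, which equals $|\lambda|$ up to a constant. So the conditions $|\lambda|\leq k$ define open subsets of $\cN$. Their successive differences are the disjoint unions of the $\cN^\lambda$ with $|\lambda|=k$.

The deformation complex of $\cN^\lambda$ is $\mathrm{ad}\,\xi:\mathfrak b\to\fn\otimes\Omega_L$, which is generically surjective. Hence $\cN^\lambda$ is smooth of dimension $\chi(\fn\otimes\Omega_L)-\chi(\mathfrak b)=d$. Conjugation by $\rho^\vee$, combined with scaling of $\xi$, contracts each fibre of $\kappa$ to $\xi_D$. So preimages of connected open sets under $\kappa$ are connected. Put
\[
\cW^\lambda(F)=\kappa_!(\mu_fF|_{\cN^\lambda})[d].
\]
\end{num}

\begin{num}
{\em Hyperbolic localization.} We need Braden's theorem \cite{Br} for sheaves that are only $\mathbb R_{>0}$-equivariant, so we recall the topological argument.

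\begin{lem}\label{lem:braden}
Let $\mathbb G_m$ act on a smooth variety. Let $M^0$ be a component of the fixed locus, with attractor and repeller $q^\pm:M^\pm\to M^0$. For a bounded below $\mathbb R_{>0}$-equivariant complex $\mathcal G$, there is a canonical isomorphism
\[
q^-_*(\mathcal G|^!_{M^-})\simeq q^+_!(\mathcal G|_{M^+}).
\]
\end{lem}
\begin{proof}
By the contraction principle, $q^-_*$ and $q^+_!$ are the $*$-restriction and the $!$-restriction to $M^0$. So the usual map goes from the left side to the right side. We check that it is invertible in a linearizing chart $M^0\times\C^{a}\times\C^{b}$, where $\C^a$ carries the positive weights.

If $\mathcal G$ is supported on $M^+$, both sides are $\mathcal G|^!_{M^0}$. So assume that $\mathcal G|_{M^+}=0$. Then the right side vanishes. The stalk of the left side at $x$ is, up to a shift, the colimit of $\RG(\mathcal U\setminus M^-,\mathcal G)$ over small boxes $\mathcal U$ around $x$. Orbits meet such a box in intervals. Flowing to the unit sphere of $\C^a$ identifies the colimit with $\RG(\{x\}\times S^{2a-1}\times\{0\},\mathcal G)$, which is zero.
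\end{proof}

\begin{proposition}\label{pro:whit}
The costalk of $\cW^\lambda(F)$ at $D$ is $\Wh_{\pi^*D}(F)$. This identification is functorial in $F$, and it holds for $!$-restrictions to families of divisors.
\end{proposition}
\begin{proof}
Trivialize all bundles along a large divisor $S\subset X\setminus\Br$, or along $\pi^{-1}S$ on $X'$. Restrict to a quasi-compact open part containing all $B$-bundles and $B^-$-bundles of the relevant degree. Then $f$ becomes a closed embedding $Q\subset Q'$ of smooth varieties, and $Q$ is a union of components of the fixed locus of $\sigma$. The normal bundle has fibre $H^1(X,\fg_{\mathcal P}\otimes L^{-1}(-S))$. By (M2) and (M3), we may compute $\mu_fF$ on $Q\subset Q'$.

As in \cite{DG}, let $\mathbb G_m$ act on the trivialization through $\rho^\vee$. The fixed points, attractors and repellers are the trivialized $T$-, $B$- and $B^-$-bundles, and $F$ is equivariant. Extend the action to the normal deformation by
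\[
a\cdot(\mathcal P',t)=(a\mathcal P',a^{-1}t).
\]
In the normal bundle at a $T$-bundle, the part coming from $\fg_j$ then has weight $j+1$. In local coordinates that are eigenfunctions for both $\mathbb G_m$ and $\sigma$, we read off the following.
\begin{itemize}
\item There is a fixed component $M^0$, namely the vector bundle with fibre $H^1(X,\fg_{-1}\otimes L^{-1}(-S))$ over the trivialized $T$-bundles of the given degree.
\item Its attractor $M^+$ lies in $t=0$. It classifies a trivialized $B$-bundle and a vector in $H^1(X,\fg_{\geq-1}\otimes L^{-1}(-S))$.
\item The part $t\neq0$ of its repeller is $\mathcal B\times\mathbb G_m$. Here $\mathcal B$ classifies trivialized $B^-$-bundles $\mathcal P'$ on $X'$ whose trivialized $T$-bundle comes from $X$.
\item On that part, $q^-(\mathcal P',t)=z(\mathcal P')/t$. Here $z:\mathcal B\to M^0$ takes the anti-invariant part of the extension class with values in $\fg_{-1}$.
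\end{itemize}
Apply Lemma \ref{lem:braden} to $j_*(F\boxtimes\C)$. Since $z_*(F|^!_{\mathcal B})$ is conic, the factor $\mathbb R_{>0}$ drops out, and we obtain
\begin{equation}\label{eq:braden}
q^+_!(\nu F|_{M^+})\simeq z_*(F|^!_{\mathcal B}).
\end{equation}

Now take Fourier--Sato transforms on $M^0$. The dual bundle has fibre $H^0(X,\fg_1\otimes\Omega_L(S))$. The points $\xi_D$ in it form a torsor over $X^\lambda$, under the group of changes of trivialization.

The annihilator of $\fg_{\geq0}$ is $\fn$, and that of $\fg_{\geq-1}$ is $\fg_{\geq2}$. The transform exchanges restriction to a subbundle with integration along the dual quotient map \cite[\S3.7]{KS}. So the left side of \eqref{eq:braden} becomes the restriction of $\mu_fF$ to $\fn$-valued fields, integrated over $B$-bundles and over $\fg_{\geq2}$-components. On our torsor, this is a shift of the pullback of $\cW^\lambda(F)$.

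On the right side, use the other expression $\mathrm{pr}_{2*}\Gamma_{\{\mathrm{Re}\geq0\}}\mathrm{pr}_1^*$ for the transform. It commutes with $!$-restriction in families. The function $\langle\xi_D,z\rangle$ is, up to a positive scalar, the function $\chi$ on $\Bun_{N^-}^{\pi^*D}$. So we obtain the Whittaker coefficients. All these isomorphisms commute with changes of trivialization, and hence descend to $X^\lambda$.

It remains to count shifts. Write $\epsilon(\mathfrak a)$ for the Euler characteristic of $\mathfrak a\otimes L^{-1}$, twisted by the $T$-bundle of $D$. The definitions of $\mu_f$ and $\cW^\lambda$ contribute $c+d$. Integration over $\fg_{\geq2}$ contributes $2\epsilon(\fg_{\leq-2})$, and taking the costalk contributes $2\epsilon(\fg_{-1})$. The terms in $\deg S$ cancel against those from the smooth pullbacks. Finally, $\dim\Bun_{N^-}^{\pi^*D}=-2\epsilon(\fn^-)-ru$. So the total is $\dim Y'-\dim\Bun_{N^-}^{\pi^*D}$, as required.
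\end{proof}

Theorem \ref{the:unfold} follows from Propositions \ref{pro:irr} and \ref{pro:whit} and the filtration in \ref{num:strata}.
\end{num}

\begin{num}
{\em The sheaves $K_U$.} Index the ordinary discs of $U$ by $a$ and the branch discs by $b$. Choose a point $y_a$ over each ordinary disc, and let $y_b$ be the ramification point over each branch disc.

\begin{corollary}\label{cor:gr}
(1) The complex $K_U$ is concentrated in degree $0$. It is an increasing union of vector bundles $K_U^{\leq k}$, with $K_U^{\leq0}=K_\emptyset=\cO$ and
\[
\mathrm{gr}_kK_U=\bigoplus_{\sum|\lambda_a|+\sum|\lambda_b|=k}\ \bigotimes_a\big(V^{\lambda_a}_{y_a}\otimes V^{\lambda_a}_{\sigma y_a}\big)\otimes\bigotimes_bV^{2\lambda_b}_{y_b}.
\]
This description is compatible with motion of the ordinary discs.

(2) If $U_1\subset U_2$ is bijective on components, then $K^{\leq k}_{U_1}\to K^{\leq k}_{U_2}$ is surjective. It is an isomorphism if $U_1$ and $U_2$ contain the same branch points.
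\end{corollary}
\begin{proof}
Filter $\cN\cap\cH_U$ as in \ref{num:strata}. The graded pieces of $\Per_U(F)$ are sums of complexes $\RGC(U^{\underline\lambda},\cW^\lambda(F))$. Here $U^{\underline\lambda}\subset X^\lambda$ is the open set of divisors supported in $U$ with prescribed degrees $\lambda_a,\lambda_b$ in the discs.

Stratify $U^{\underline\lambda}$ by the multiplicities at the moving points and at the branch points. By Proposition \ref{pro:whit} and (L2), the $!$-restrictions of $\cW^\lambda(F)$ to the strata are locally constant. Radial scaling in the discs preserves the strata, and makes $U^{\underline\lambda}$ an open cone with vertex $D=\sum\lambda_a\pi(y_a)+\sum\lambda_b\pi(y_b)$. So $\RGC$ is the costalk at $D$. Since
\[
\pi^*D=\sum\lambda_a(y_a+\sigma y_a)+\sum2\lambda_by_b,
\]
assertion (1) follows from (L1) and (L2).

For (2), we test surjectivity on graded pieces and on the objects $F_V$. In degree $0$, a graded piece is $H^d_c(\kappa^{-1}U^{\underline\lambda},\mu_fF_V)$. The stack here is smooth and connected of dimension $d$. The sheaf lies in $\pD^{\leq0}$, by Lemma \ref{lem:finite}(2) and (M4). So this group is a quotient of the coinvariants of the generic local system in degree $-d$. It is therefore generated by classes supported in any nonempty open subset. This proves surjectivity. The last assertion follows by comparing ranks.
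\end{proof}
\end{num}

\begin{num}
{\em Proof of Proposition \ref{pro:reg}.} The action of $\iota$ on $\mathrm{Rep}(\Gc)$ defines an extension $\Gh$ of $\mathbb Z/2$ by $\Gc$, which depends only on $G$. We use the notation of \ref{num:inv} for this extension, and identify it in the course of the proof.

By Tannaka duality, a descent of $E$ is a locally constant family of tensor isomorphisms $V_y\simeq(\iota V)_{\sigma y}$ whose square is the identity. The $K_U$ are ordinary sheaves, by Corollary \ref{cor:gr}. So by Corollary \ref{cor:beta}, the matrix coefficients of $\beta$ make $K_U$ a module over the functions on $Z_U^+$. For a branch disc, the equation defining $\Inv$ comes from moving $y$ to $\sigma y$ around the ramification point. Acting on the section $1\in K_U^{\leq0}$ gives maps
\[
a_U:\cO(Z_U^+)\longrightarrow K_U
\]
of sheaves on $\LS$, compatible with inclusions of multidiscs.

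{\em Suppose first that all $k_0$ discs of $U$ are ordinary.} By the Peter--Weyl theorem,
\[
\cO_U=\bigotimes_a\bigoplus_{\lambda_a}V^{\lambda_a}_{y_a}\otimes V^{\lambda_a}_{\sigma y_a}.
\]
We filter this algebra by $\sum|\lambda_a|$. As the discs move, $a_U$ is a map of local systems on the space of tuples $(y_a)$ with distinct images in $X\setminus\Br$. The fundamental group of this space maps onto $\pi_1(X')^{k_0}$.

Take the fibre at a large $E$. The monodromy acts on the source $\cO(\Gc^{k_0})$ through a dense subgroup of $(\Gc\times\Gc)^{k_0}$. The kernel of $a_U$ is an invariant ideal that does not contain $1$, so it is zero. The Peter--Weyl summands are irreducible and pairwise non-isomorphic under the monodromy. By Corollary \ref{cor:gr}(1), each of them occurs exactly once in $\mathrm{gr}\,K_U$, in the same filtration degree. So at $E$, the map $a_U$ takes $\cO_U^{\leq k}$ isomorphically onto $K_U^{\leq k}$.

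By Lemma \ref{lem:large}, the scheme $\cR$ is reduced and its large points are dense. Hence $a_U$ maps $\cO_U^{\leq k}$ into $K_U^{\leq k}$ over all of $\cR$. These are vector bundles of the same rank. The zero locus of the determinant is a divisor without large points, so it is empty by the same lemma. Thus $a_U$ is a filtered isomorphism.

{\em Now let $U$ also have $k_1$ branch discs.} Let $U^\circ\subset U$ be obtained by replacing each branch disc with an ordinary subdisc. By Corollary \ref{cor:gr}(2), $\cO_{U^\circ}^{\leq k}$ maps onto $K_U^{\leq k}$. So $a_U$ is surjective, and $K_U$ is the algebra of a closed subscheme of $Z_U^+$. Let $\mathcal Z\subset\Gc^{k_0}\times\Inv^{k_1}$ be its fibre at an arbitrary point $E$. The image of the $k$-th Peter--Weyl step in $\cO(\mathcal Z)$ has dimension
\[
n_k=\sum_{\sum|\lambda_a|+\sum|\lambda_b|\leq k}\ \prod_a(\dim V^{\lambda_a})^2\prod_b\dim V^{2\lambda_b}.
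\]
By Weyl's dimension formula, $n_k$ has polynomial growth of degree $k_0\dim G+k_1\dim B$. The Peter--Weyl filtration has a finitely generated Rees algebra, so this degree equals $\dim\mathcal Z$. By \ref{num:inv}, if $k_1>0$ then the split class $C$ exists and $\mathcal Z\supset\Gc^{k_0}\times C^{k_1}$.

Applying this to a single ramified cover shows that $\Gh\simeq\Gc\rtimes\langle\theta\rangle$. Since $\Gh$ depends only on $G$, the same holds for \'etale covers.

The involution $\theta$ exchanges two opposite Borel subgroups. So the highest weight vector of the summand $V^\lambda\boxtimes V^\lambda$ of $\cO(\Gc\theta)$ does not vanish at $\theta$. It restricts to a highest weight vector of weight $2\lambda$ in $\cO(C)$. Hence the image of the $k$-th step in $\cO(\Gc^{k_0}\times C^{k_1})$ already has dimension at least $n_k$. It follows that $\mathcal Z=\Gc^{k_0}\times C^{k_1}$ as schemes.

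Thus $K_U$ and $\cO_U$ define quotient bundles of each $\cO_{U^\circ}^{\leq k}$ that agree at every point. They coincide, because $\cR$ is reduced. So $a_U$ induces an isomorphism $\cO_U\simeq K_U$. Both diagrams lie in the heart of $\QCoh(\LS)$, so compatibility with inclusions is all that is needed to identify them. \qed
\end{num}

\section{A bound for non-tempered sheaves}\label{sec:bound}

\begin{num}
{\em Stalks at unstable bundles.} In this section $F$ is compact and $\LL F$ lies in degrees $\geq0$. The constants $O(1)$ depend only on $G$ and $\pi$.

\begin{lem}\label{lem:stalk}
For every bundle $\mathcal P$ on $X$, the stalk of $F$ at $\pi^*\mathcal P$ lies in degrees at least $2\dim\mathrm{Aut}(\mathcal P)-O(1)$.
\end{lem}
\begin{proof}
We first reduce to constructible $F$. Let $H^j$ be the lowest nonzero cohomology of the stalk. It is a finite $A$-module, by Lemma \ref{lem:finite}(1). If its support has positive dimension, choose $a\in A$ that is nonconstant on a component of the support. For general $t\in\C$, the function $a-t$ vanishes somewhere on the support, and is a nonzerodivisor on the cohomology of both $\LL F$ and the stalk. Replace $F$ by the cone of $a-t$. This preserves the hypothesis and the nonvanishing of $H^j$, and lowers the dimension of the support.

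Once the support is finite, choose a maximal ideal in it and replace $F$ by the iterated fibre of a set of generators. Again the hypothesis and the nonvanishing of $H^j$ persist. All stalks are now finite-dimensional.

Next, $\mathrm{CT}_PF\in\pD^{\geq-a_0}$ for every $P$. Indeed, let $F_M={}^p\tau^{<-a_0}\mathrm{CT}_PF$. By \eqref{eq:eis}, $\LL\,\mathrm{Eis}_PF_M$ lies in negative degrees, so it has no nonzero map to $\LL F$. By adjunction, $F_M=0$.

Now coarsen the Harder--Narasimhan reduction of $\mathcal P$ to the parabolic $P$ whose unipotent radical contains exactly the simple roots of slope greater than $g'-1$. Put $\delta=\deg\fn_P$. The slopes of $\fn_P$ exceed $g'-1$, those of $\fg/\mathfrak p$ are negative, and those of the Levi factor are bounded. Hence
\[
H^1(X',\pi^*\fn_P)=0,\qquad\dim\mathrm{Aut}(\mathcal P)\leq\delta+O(1).
\]
Let $b\in\Bun_M(X')$ be the pullback of the Levi bundle. The fibre of $q$ over $b$ is the classifying stack of a unipotent group of dimension $2\delta+O(1)$. Near $b$, the map $q$ for $P^-$ has relative dimension $2\delta+O(1)$. By (L4),
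\[
F_{\pi^*\mathcal P}=(q_!p^*F)_b[-4\delta+O(1)]=(\mathrm{CT}_{P^-}F)_b[-2\delta+O(1)].
\]
This complex lies in degrees at least $2\delta-O(1)$.
\end{proof}
\end{num}

\begin{num}
{\em Proof of Proposition \ref{pro:bound}.} Let $Y^\square\to Y$ be the $G$-torsor of trivializations at $\pi(y_0)$. The stabilizer of a point of $Y^\square$ over $\mathcal P$ is unipotent, of dimension $v\leq\dim\mathrm{Aut}(\mathcal P)$. The compactly supported cohomology of its classifying stack is $\C[2v]$.

Stratify each quasi-compact open part of $Y^\square$ by gerbes over schemes. On a scheme, $\RGC$ is left t-exact. So Lemma \ref{lem:stalk} gives
\[
\RGC(Y^\square,F|_{Y^\square})\in D^{\geq-O(1)}.
\]

It remains to remove the trivialization. Let $c_1,\dots,c_l$ be homogeneous polynomial generators of $H^*(BG)$. They act on sheaves on $Y'$ through the fibre of the universal bundle at $y_0$. Put $F_0=F$ and
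\[
F_i=\mathrm{cone}\big(c_i:F_{i-1}[-\deg c_i]\to F_{i-1}\big).
\]
The direct image of $\C$ under $\mathrm{pt}\to BG$ is the Koszul complex on the $c_i$. So the bound above says that $\Per(F_l)\in D^{\geq-a}$ for a constant $a$.

Each $F_{i-1}$ is compact. Its Ext algebra is bounded, by the proof of Lemma \ref{lem:finite}(1), so $c_i$ acts on it nilpotently. If $\Per(F_i)\in D^{\geq-a}$, then $c_i$ maps onto $H^k\Per(F_{i-1})$ for every $k<-a$. Iterating and using nilpotence shows that these groups vanish. Descending induction on $i$ gives $\Per(F)\in D^{\geq-a}$. \qed
\end{num}

\end{document}
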